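\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{mathrsfs,latexsym,amsthm,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}[lemma]{Theorem}

\begin{document}

\title[A complexity threshold]{A complexity threshold for the Tarski alternative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Tarski alternative is known to fail for Boolean inverse monoids in general.
We show that it can fail only when the complexity of the monoid is doubly exponential, the greatest order of growth possible.
Our main theorem states that below this threshold the type monoid is almost unperforated,
so that both the Tarski alternative and dynamical comparison hold.
No amenability, freeness or minimality is assumed, and the threshold is sharp.
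The theorem applies to every subshift of less than doubly exponential complexity over an arbitrary finitely generated group,
to null actions on Boolean spaces, to Lipschitz actions on Cantor sets of finite box dimension,
and to groups definable in NIP structures.
\end{abstract}

\maketitle

\section{Introduction}

Whether Tarski's theorem on paradoxical decompositions survives a restriction on the pieces depends on how complicated those pieces are.
The natural setting for this question was set up by Kudryavtseva, Lawson, Lenz and Resende \cite{KLLR}.
They attached to each Boolean inverse monoid a commutative monoid, its type monoid, with a distinguished element $\mathbf{u}$,
and showed that there is no invariant mean precisely when $(n+1)\mathbf{u} \leq n\mathbf{u}$ for some $n$.
A true paradox is the case $n=1$, and they reduced to this case when all subsets of a set are allowed as pieces.
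In general no such reduction exists \cite{AE,Wehrung},
and Boldrini and Prasad \cite{BP} have recently shown that type monoids can be badly behaved even for minimal actions on the Cantor set.
The property at stake is almost unperforation.
For minimal actions it amounts to the dynamical comparison of Kerr \cite{Kerr,Melleray},
which has become a basic hypothesis in the structure theory of crossed products.
Comparison was proved for zero-dimensional actions of groups of subexponential growth by Downarowicz and Zhang \cite{DZ},
and of all countably infinite amenable groups by Glasner and Liu \cite{GL}.
It was proved for minimal amenable actions of many non-amenable groups in \cite{GGKN},
and for minimal principal amenable groupoids over the Cantor set by Elek and Tim\'ar \cite{ET}.
Each of these theorems rests on amenability.
We shall give a criterion of a different kind, which makes no assumption about the geometry of the orbits and merely counts pieces.
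The rest of this section fixes terminology and states the criterion.

For inverse semigroups we follow \cite{Lawson}.
We write $E(S)$ for the idempotents of an inverse semigroup $S$, and put $\mathbf{d}(s) = s^{-1}s$ and $\mathbf{r}(s) = ss^{-1}$.
For idempotents, $e \leq_{J} f$ means that $\mathbf{d}(s) = e$ and $\mathbf{r}(s) \leq f$ for some $s$.
Elements $s$ and $t$ are {\em compatible} if $s^{-1}t$ and $st^{-1}$ are idempotents, and {\em orthogonal} if both products are zero.
A {\em Boolean inverse monoid}, or just {\em Boolean monoid}, is an inverse monoid with zero whose idempotents form a Boolean algebra,
in which compatible pairs have joins, and in which multiplication distributes over these joins.
For each non-zero idempotent $e$, the {\em local monoid} $eSe$ is again Boolean.
The compact open bisections of an ample groupoid with compact unit space form a Boolean monoid, and this is the example to keep in mind.

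An {\em invariant mean} on $S$ is a finitely additive function $\mu \colon E(S) \rightarrow [0,1]$
such that $\mu(1) = 1$ and $\mu(\mathbf{d}(s)) = \mu(\mathbf{r}(s))$ for all $s$.
We call $S$ {\em weakly paradoxical} if it has two elements with domain $1$ and with orthogonal ranges.
The {\em type monoid} $\mathsf{T}(S)$ is recalled in Section~2.
It is preordered by putting $a \leq b$ when $b = a + c$ for some $c$,
and $b$ is an {\em order-unit} if every element lies beneath a multiple of $b$.
It is {\em almost unperforated} if
$$(n+1)a \leq nb \quad \mbox{implies} \quad a \leq b$$
for all elements $a$ and $b$ and all $n \geq 1$.

One further definition is needed.
Let $F$ be a finite subset of $S$.
The idempotents $\mathbf{d}(w)$, where $w$ is a product of at most $r$ elements of $F \cup F^{-1}$, generate a finite Boolean subalgebra of $E(S)$.
Denote the number of its atoms by $c_{F}(r)$.
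Counting the products gives the bound
$$c_{F}(r) \leq 2^{(2|F|+1)^{r}},$$
valid in every Boolean monoid.
We say that $S$ has {\em moderate complexity} if, for every finite $F \subseteq S$ and every $\varepsilon > 0$, there are arbitrarily large $r$ such that
$$c_{F}(r) \leq 2^{2^{\varepsilon r}}.$$
Thus all that is excluded is doubly exponential growth.\\

\noindent
{\bf Convention. }Boolean monoids satisfy $0 \neq 1$.
A {\em Boolean space} is a non-empty, compact, zero-dimensional Hausdorff space.
No countability assumptions are made unless stated, and $[n]$ denotes $\{1,\ldots,n\}$.\\

Our main result is Theorem~\ref{thm:main}: {\em the type monoid of a Boolean monoid of moderate complexity is almost unperforated}.
The Tarski alternative and comparison follow in Theorem~\ref{thm:TA}, and Proposition~\ref{prop:sharp} shows that the bound cannot be relaxed.
The theorem contains the comparison theorem of \cite{DZ},
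but its main interest is that it applies to non-amenable actions of non-amenable groups.
It does not contain the theorems of \cite{GL} and \cite{ET}, since amenable actions can have doubly exponential complexity.

Several ideas in the proof come from elsewhere.
The plan of first proving that $3a \leq 2b$ implies $a \leq b$, and then improving this by matching arguments, is due to Glasner and Liu \cite{GL}.
That implication asks for an orientation without sinks of a cubic graph,
a problem known to be obstructed in Borel combinatorics \cite{Marks} and in distributed computing \cite{Brandt}.
From the latter subject we borrow the use of an invariant order on a free group to break symmetry \cite{GHS},
and the removal of randomness by counting all possible local inputs \cite{CKP}.
Our double exponential is the counterpart of the double logarithm in the lower bound of \cite{Brandt}.
None of the results just mentioned is used in the proof.

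\section{Preliminary results and examples}

In this section we put the type monoid into a convenient form, relate it to invariant means, and show how widely our hypothesis holds.

\subsection{Basics}

Let $S$ be a Boolean monoid and let $X$ be the Stone space of $E(S)$.
We identify idempotents with clopen subsets of $X$.
Each $s \in S$ then acts as a homeomorphism from $\mathbf{d}(s)$ onto $\mathbf{r}(s)$, and products act as composites.
Put $\Omega = X \times \mathbb{N}$, call the sets $X \times \{i\}$ its {\em levels}, and call a compact open subset of $\Omega$ a {\em figure}.
A {\em move} is an injective map $\varphi$ from a figure into $\Omega$ whose domain is a finite disjoint union of figures $U \times \{i\}$,
on each of which $\varphi(x,i) = (sx,j)$ for some $j$ and some $s \in S$ with $U \subseteq \mathbf{d}(s)$.
Moves are closed under inversion, composition and restriction to figures,
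and under finite unions with disjoint domains and disjoint images.

The pieces of a move that lead from level $i$ to level $j$ have an orthogonal join $s_{ji} \in S$.
The matrix $(s_{ji})$ is a rook matrix in the sense of \cite{KLLR}, and every rook matrix induces a move.
The type monoid $\mathsf{T}(S)$ of \cite{KLLR} may therefore be described as follows.
Its elements are the classes $[A]$ of figures, two figures being identified when some move carries one onto the other.
Addition is disjoint union, and $[A] \leq [B]$ if, and only if, some move carries $A$ into $B$.
If $I$ is a finite set, we regard $A \times I$ as a figure by putting the copies of $A$ on different levels.

Put $\delta(e) = [e \times \{1\}]$ and $\mathbf{u} = \delta(1)$.
Then $\delta(e) \leq \delta(f)$ if, and only if, $e \leq_{J} f$,
and $S$ is weakly paradoxical if, and only if, $2\mathbf{u} \leq \mathbf{u}$.
We call $f$ {\em large} if $\delta(f)$ is an order-unit.
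Every invariant mean extends to an additive map from $\mathsf{T}(S)$ to $[0,\infty)$.

Let $\Phi$ be a finite set of moves closed under inversion.
A {\em word} is a finite sequence of elements of $\Phi$, and it acts as their composite.
The {\em $r$-view} of a point $\omega \in \Omega$ is the set of words of length at most $r$ that are defined at $\omega$.
Denote the number of distinct $r$-views by $t_{\Phi}(r)$.

\begin{lemma}\label{lem:views} Let $\Phi$ be as above.
\begin{enumerate}

\item The points with a given $r$-view form a clopen set.

\item If a word $w$ of length $l$ is defined at $\omega$, then the $r$-view of $w\omega$ is determined by the $(r+l)$-view of $\omega$.

\item There are a finite set $F \subseteq S$ and an integer $m$ such that $t_{\Phi}(r) \leq m\,c_{F}(r) + 1$ for all $r$.

\end{enumerate}
\end{lemma}
\begin{proof} Parts (1) and (2) follow at once from the definition.
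For (3), suppose that the elements of $\Phi$ involve only the first $m$ levels, and let $F$ consist of the entries of rook matrices inducing them.
A word is defined at $(x,i)$ exactly when $x$ lies in the domain of one of the corresponding products of matrix entries that start at level $i$.
So the $r$-view of $(x,i)$ depends only on $i$ and on which of the $c_{F}(r)$ atoms contains $x$.
Points above level $m$ all have the same view.
\end{proof}

By part (1), an injective map on a figure that sends each point $\omega$ to $w\omega$, for a word $w$ determined by the $r$-view of $\omega$, is a move.
We shall use this without comment.

\subsection{Comparison}

The next lemma is of a standard kind; compare \cite{OPR} and \cite{Melleray}.
Its hypothesis on means is vacuous when there are none.

\begin{lemma}\label{lem:means} Let $a,b \in \mathsf{T}(S)$, where $b$ is an order-unit.
If $\mu(a) < \mu(b)$ for every invariant mean $\mu$, then $(n+1)a \leq nb$ for some $n \geq 1$.
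\end{lemma}
\begin{proof} The class of a figure depends only on the continuous function that counts its points above each $x \in X$.
Sums of such functions correspond to sums of classes.
Let $f$ and $g$ be functions representing $a$ and $b$.
The finitely additive probability measures on $E(S)$ form a compact space,
in which the closed conditions $\mu(g - f) \leq 0$ and $\mu(\mathbf{d}(s)) = \mu(\mathbf{r}(s))$, for $s \in S$, have no common solution.
Hence there is already no solution when $s$ is restricted to some finite set $\{s_{1}, \ldots, s_{q}\}$.

This is a rational linear system on a finite Boolean subalgebra of $E(S)$, and every probability measure on that subalgebra extends to $E(S)$.
By Farkas's lemma, there are integers $N \geq 0$ and $\lambda_{1}, \ldots, \lambda_{q}$ such that
$$N(g - f) + \sum_{i} \lambda_{i} \left( 1_{\mathbf{d}(s_{i})} - 1_{\mathbf{r}(s_{i})} \right) \geq 1$$
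everywhere on $X$.
Replacing $s_{i}$ by its inverse where necessary, we may take each $\lambda_{i} \geq 0$.
Put $z = \sum_{i} \lambda_{i} \delta(\mathbf{d}(s_{i}))$.
Then $Na + \mathbf{u} + z \leq Nb + z$, and so by induction
$$m(Na + \mathbf{u}) + z \leq mNb + z$$
for all $m$.
Choose $j \geq 1$ with $a \leq j\mathbf{u}$ and $z \leq jb$, and take $m = j(j+1)$.
We obtain $(mN + j + 1)a \leq (mN + j)b$.
\end{proof}

\subsection{Examples of moderate complexity}

Let a group $G$ act by homeomorphisms on a Boolean space $X$.
Denote by $S(G,X)$ the Boolean monoid of all homeomorphisms between clopen sets that agree with elements of $G$ on the parts of a finite clopen partition.
Its type monoid is the clopen type semigroup of the action, and its invariant means correspond to the invariant Radon probability measures.
We say that the action has moderate complexity if $S(G,X)$ does.

Let $K \subseteq G$ be finite and let $\mathcal{P}$ be a finite clopen partition of $X$.
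The {\em pattern} of $x$ is the map $K \rightarrow \mathcal{P}$ that sends $g$ to the part containing $gx$.
Write $P(K,\mathcal{P})$ for the number of patterns that occur.
A family of subsets of $X$, indexed by a finite set $J$, is {\em independent} if it cuts $X$ into $2^{|J|}$ non-empty pieces.
The action is {\em null} if, for each clopen set $U$, the independent families of translates of $U$ have bounded size;
this is the zero-dimensional form of zero sequence entropy \cite{KL}.

\begin{lemma}\label{lem:patterns} For each finite $F \subseteq S(G,X)$ there are $K$ and $\mathcal{P}$ as above, with $1 \in K$,
such that $c_{F}(r) \leq P(K^{r},\mathcal{P})$ for all $r$.
\end{lemma}
\begin{proof} Choose $K$ and $\mathcal{P}$ so that the domain of each element of $F \cup F^{-1}$ is a union of parts,
on each of which it agrees with an element of $K$.
The pattern of $x$ on $K^{r}$ then determines which products of at most $r$ factors are defined at $x$.
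\end{proof}

\begin{proposition}\label{prop:examples} An action of $G$ on a Boolean space $X$ has moderate complexity in each of the following cases.
\begin{enumerate}

\item $G$ is finitely generated, and $X$ is a subshift whose number $p_{X}(r)$ of patterns on the ball of radius $r$ satisfies
$$\liminf_{r \rightarrow \infty} \frac{\log \log (p_{X}(r) + 2)}{r} = 0.$$

\item The action is null.

\item $X$ has a compatible metric of finite upper box dimension for which each element of $G$ is Lipschitz.

\item Every finitely generated subgroup of $G$ has subexponential growth.

\end{enumerate}
\end{proposition}
\begin{proof} In view of Lemma~\ref{lem:patterns}, we fix $K$ and $\mathcal{P}$ and estimate $P(K^{r},\mathcal{P})$.

(1) There is a constant $L$ such that $P(K^{r},\mathcal{P}) \leq p_{X}(Lr + L)$.
Since $p_{X}$ is non-decreasing, the hypothesis gives the required bound for arbitrarily large $r$.

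(2) Suppose that no part of $\mathcal{P}$ has an independent family of more than $d$ translates $g^{-1}U$ with $g \in K^{r}$.
The Sauer--Shelah lemma \cite{Sauer}, applied to each part, gives
\begin{equation}\label{eq:sauer}
P(K^{r},\mathcal{P}) \leq (|K|^{r} + 1)^{d\,|\mathcal{P}|}.
\end{equation}
For a null action $d$ does not depend on $r$, so the growth is at most exponential.

(3) Let $L \geq 1$ be a Lipschitz constant for all elements of $K$, and let $\eta > 0$ be a lower bound for the distances between distinct parts.
Points at distance less than $\eta L^{-r}$ have the same pattern on $K^{r}$.
Finite box dimension means that $X$ is covered by at most exponentially many sets of diameter less than $\eta L^{-r}$.

(4) Here $P(K^{r},\mathcal{P}) \leq |\mathcal{P}|^{|K^{r}|}$, and $|K^{r}|$ grows subexponentially.
\end{proof}

Case (3) includes every group of almost automorphisms of a locally finite regular tree acting on a closed invariant set of ends,
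and every subgroup of $\mathrm{GL}_{n}(\mathbb{Q}_{p})$ acting on a closed invariant subset of projective space.

\subsection{The position of the threshold}

The following shows that no fixed positive $\varepsilon$ would do in case (1) above.

\begin{proposition}\label{prop:sharp} There is a finitely generated free group $G$ with the following property.
For each $\varepsilon > 0$ there is a subshift over $G$ with at most $2^{2^{\varepsilon r}}$ patterns on the ball of radius $r$, for all large $r$,
whose type monoid is not almost unperforated.
\end{proposition}
\begin{proof} By \cite{BP}, a free group of countable rank has an action on the Cantor set in whose type monoid
$(n+1)a \leq nb$ and $a \nleq b$ for some $a$, $b$ and $n$.
A move witnessing the first relation involves finitely many free generators $g_{1}, \ldots, g_{k}$ and finitely many clopen sets.
Let $G$ be the group they generate, and code points by these clopen sets.
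This gives a subshift $X \subseteq \Sigma^{G}$ in which both relations persist, the second because moves lift along the coding map.

Fix $L \geq 2$, and let $V$ consist of $0$ and the pairs $(i,j)$ with $i \in [k]$ and $j \in [L-1]$.
Let the $i$th generator of $G$ act on $X' = X \times V$ by
$$(x,0) \mapsto (x,(i,1)) \mapsto \cdots \mapsto (x,(i,L-1)) \mapsto (g_{i}x,0),$$
fixing all other points.
This is a subshift over the alphabet $\Sigma \times V$.
Moves between copies of $X \times \{0\}$ are exactly the moves of the original action, so both relations hold for $X'$ too.

A word of length $r$ sends $(x,v)$ to a point $(gx,v')$, where $g$ depends only on the word and on $v$.
It traces a path of length at most $r$ in the Cayley tree of $G$ with each edge subdivided into $L$ parts.
The ends of this path are within distance $L$ of two original vertices that are $L|g|$ apart, and so $|g| \leq r/L + 2$.
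Thus $p_{X'}(r) \leq |V|\,|\Sigma|^{(2k+1)^{r/L+2}}$, and it remains to take $L$ large.
\end{proof}

\section{Almost unperforation and the Tarski alternative}

We now prove the theorem announced in the introduction.

\begin{theorem}[The complexity threshold]\label{thm:main}
Let $S$ be a Boolean monoid of moderate complexity.
Then $\mathsf{T}(S)$ is almost unperforated.
\end{theorem}

The proof has two independent halves.
The first reduces almost unperforation to its case $n = 2$, and is valid in every Boolean monoid.
The second settles that case by counting views.
We start with two lemmas on cancellation.
The first is a familiar property of refinement monoids; compare \cite{Wehrung92}.

\begin{lemma}\label{lem:room} Suppose that $x + z \leq y + z$ in $\mathsf{T}(S)$, and let $T \geq 1$.
Then $x = s + l$ where $s \leq y$ and $Tl \leq z$.
\end{lemma}
\begin{proof} Represent $x$, $y$ and $z$ by disjoint figures $A$, $B$ and $Z$, and let $\varphi \colon A \cup Z \rightarrow B \cup Z$ be a move.
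Since $\varphi$ is injective and its image misses $A$, the forward trajectories of the points of $A$ neither repeat a point nor meet each other.
Let $L$ be the figure of those points of $A$ whose first $T$ images lie in $Z$.
Then $\varphi L, \ldots, \varphi^{T}L$ are disjoint subsets of $Z$.
Every other point of $A$ reaches $B$ within $T$ steps, and sending it to its point of arrival is a move.
Put $l = [L]$ and $s = [A \setminus L]$.
\end{proof}

\begin{lemma}\label{lem:matching} Suppose that $na \leq nb + l$ in $\mathsf{T}(S)$.
Then $a = c + a'$ and $b = c + b'$ where $na' \leq nc + l$.
\end{lemma}
\begin{proof} Let $\varphi \colon A \times [n] \rightarrow (B \times [n]) \sqcup L$ be a move, where $A$, $B$ and $L$ represent $a$, $b$ and $l$.
Let $\varphi_{ij}$ be the part of $\varphi$ that leads from the $i$th copy of $A$ to the $j$th copy of $B$.
Build a move $\pi$ from part of $A$ to $B$ by taking the pairs $(i,j)$ in turn.
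At each turn, add the restriction of $\varphi_{ij}$ to those points that are not yet in the domain of $\pi$ and whose images are not yet in its image.
Let $A'$ be the set of points of $A$ left over at the end.
If $v \in A'$, then every point $\varphi_{ij}v$ that is defined lies in the image $C$ of $\pi$.
Thus $\varphi$ carries $A' \times [n]$ into $(C \times [n]) \sqcup L$.
Put $c = [C]$, $a' = [A']$ and $b' = [B \setminus C]$.
\end{proof}

For minimal group actions, the following reduction is made in \cite{GL}.

\begin{proposition}\label{prop:reduction} Let $S$ be any Boolean monoid.
If $3x \leq 2y$ implies $x \leq y$ for all $x,y \in \mathsf{T}(S)$, then $\mathsf{T}(S)$ is almost unperforated.
\end{proposition}
\begin{proof} By induction, $3^{h}x \leq 2^{h}y$ implies $x \leq y$.
Hence for each positive integer $C$ there is a positive integer $M(C)$ such that
\begin{equation}\label{eq:division}
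M(C)\,x \leq Cy \quad \mbox{implies} \quad x \leq y.
\end{equation}
Suppose that $(n+1)a \leq nb$.
Put $k = M((2n+1)(n+1))$ and $T = M(kn)$.

We first match all but a small part of $a$ with a part of $b$.
We shall construct decompositions $a = C_{j} + a_{j}$ and $b = C_{j} + b_{j}$ for $0 \leq j \leq k$,
beginning with $C_{0} = 0$, $a_{0} = a$ and $b_{0} = b$.
Given the $j$th pair, we have $na_{j} + nC_{j} \leq nb_{j} + nC_{j}$.
Lemma~\ref{lem:room} provides an element $l_{j}$ with
$$na_{j} \leq nb_{j} + l_{j} \quad \mbox{and} \quad Tl_{j} \leq nC_{j} \leq nb.$$
By Lemma~\ref{lem:matching}, we may write $a_{j} = c_{j+1} + a_{j+1}$ and $b_{j} = c_{j+1} + b_{j+1}$ where $a_{j+1} \leq nc_{j+1} + l_{j}$.
Put $C_{j+1} = C_{j} + c_{j+1}$.
Now $T(l_{0} + \cdots + l_{k-1}) \leq knb$, and so $l_{0} + \cdots + l_{k-1} \leq b$ by \eqref{eq:division}.
The $a_{j}$ decrease, whence
$$ka_{k} \leq a_{1} + \cdots + a_{k} \leq nC_{k} + b \leq (n+1)b.$$
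Writing $c$, $a'$ and $b'$ for $C_{k}$, $a_{k}$ and $b_{k}$, we have
$$a = c + a', \quad b = c + b' \quad \mbox{and} \quad ka' \leq (n+1)b.$$

It remains to find room for $a'$.
We have $c + nc \leq (n+1)a \leq nb' + nc$.
By Lemma~\ref{lem:room}, we may write $c = s + l$ where $s \leq nb'$ and $kl \leq nc \leq nb$.
In particular, $b = s + l + b' \leq (n+1)(l + b')$.
Therefore
$$k(l + a') \leq (2n+1)b \leq (2n+1)(n+1)(l + b').$$
By \eqref{eq:division} and the choice of $k$, it follows that $l + a' \leq l + b'$.
Adding $s$ to both sides gives $a \leq b$.
\end{proof}

We turn to the second half.
Let $\Phi$ be a finite set of moves closed under inversion, and let $N$ and $Y$ be figures.
Call an injection
$$\Theta \colon N \times [M] \rightarrow Y \times [C]$$
{\em $r$-local} if the $r$-view of a point $\omega$ determines whether $\omega \in N$ and, when it does belong to $N$,
determines for each $m \in [M]$ a word $w$ of length at most $r$ and an index $c$ such that $\Theta(\omega,m) = (w\omega,c)$.
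Such an injection offers $M$ options to each point of $N$, while each point of $Y$ is offered at most $C$ times.

\begin{lemma}\label{lem:selection} If there is an $r$-local injection $\Theta \colon N \times [M] \rightarrow Y \times [C]$ and
$$t_{\Phi}(3r) < \exp(M/C^{2}),$$
then $[N] \leq [Y]$.
\end{lemma}
\begin{proof} Give each $y \in Y$ a {\em label} $\lambda_{y}$.
This is the partial function from $[C]$ to $[M]$ for which $\lambda_{y}(c) = m$ when $(y,c) = \Theta(\omega,m)$ for some $\omega$.
To compute it we need only inspect the $r$-views of the points $w^{-1}y$, where $w$ has length at most $r$.
So $\lambda_{y}$ is determined by the $2r$-view of $y$.

For $\omega \in N$, write $\Theta(\omega,m) = (y_{m},c_{m})$, and define the {\em profile} of $\omega$ to be the sequence of pairs $(\lambda_{y_{m}},c_{m})$ for $m \in [M]$.
It is determined by the $3r$-view of $\omega$, so there are at most $t_{\Phi}(3r)$ profiles.
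Observe that $\lambda_{y_{m}}(c_{m}) = m$.
A label takes at most $C$ values, and therefore occurs for at most $C$ indices $m$ in any one profile.
Hence every profile contains at least $M/C$ distinct labels.

Assign to each label $\lambda$ an index $\rho(\lambda) \in [C]$, uniformly and independently at random.
Say that a profile {\em wins at $m$} if $\rho(\lambda_{y_{m}}) = c_{m}$.
This has probability $1/C$, and these events are independent for indices $m$ with distinct labels.
So the probability that a given profile wins nowhere is at most
$$(1 - 1/C)^{M/C} \leq \exp(-M/C^{2}).$$
By our hypothesis, there is a choice of $\rho$ for which every profile wins somewhere.
Fix one, and send $\omega$ to $y_{m}$, where $m$ is the least index at which its profile wins.
If $\omega$ is sent to $y$, then $\Theta(\omega,m) = (y,\rho(\lambda_{y}))$, and so $y$ determines $\omega$.
The map is thus injective.
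It is given by words that depend only on $3r$-views, and hence is a move.
\end{proof}

The relation $3a \leq 2b$ offers only three options to each point, and in general no rearrangement offers many more to all of them.
The idea of the next proof is to satisfy most points directly, in such a way that those remaining have exponentially many options within a linear distance.

\begin{proposition}\label{prop:three-two} Let $S$ be any Boolean monoid and suppose that $3a \leq 2b$ in $\mathsf{T}(S)$.
Then there is a finite set of moves $\Phi$, closed under inversion, with the following property.
If
\begin{equation}\label{eq:count}
t_{\Phi}(24k) < \exp \left( \frac{2^{k}}{16k^{2}} \right)
\end{equation}
for some $k \geq 1$, then $a \leq b$.
\end{proposition}
\begin{proof} Represent $a$ and $b$ by disjoint figures $A$ and $B$, and let $\theta \colon A \times [3] \rightarrow B \times [2]$ be a move.
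We call the points of $A$ {\em vertices} and those of $B$ {\em edges}.
Each vertex $v$ has three {\em ports} $(v,i)$, and each edge $\beta$ has two {\em ends} $(\beta,j)$.
The map $\theta$ attaches every port to an end, no end receiving more than one port.
Let $\theta_{ij}$ be the move defined by $\theta_{ij}v = \beta$ when $\theta(v,i) = (\beta,j)$.
Let $\Phi$ consist of these six moves and their inverses.
Fix $k$ satisfying \eqref{eq:count}, and put $M = 2^{k}$.

{\em Step 1: a free group.}
For $i,i' \in [3]$, put $\sigma_{ii'} = \theta_{i'2}^{-1}\theta_{i1}$.
Let $\tau_{i}$ be the identity map on the set of vertices whose $i$th port is attached to an edge with its other end vacant.
Let $\mathbb{F}$ be the free group on the twelve symbols $\sigma_{ii'}$ and $\tau_{i}$, and call these symbols and their formal inverses {\em letters}.
Each $g \in \mathbb{F}$ acts partially on $A$ through its reduced spelling, read from right to left.
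If $h$ is defined at $v$ and $g$ is defined at $hv$, then $gh$ is defined at $v$ and sends it to $g(hv)$.

We say that $\sigma_{ii'}$ {\em leaves} by port $i$, that $\sigma_{ii'}^{-1}$ leaves by port $i'$, and that $\tau_{i}$ and $\tau_{i}^{-1}$ leave by port $i$.
If a port of $v$ is attached to an edge with both ends occupied, then exactly one letter defined at $v$ leaves by that port.
Otherwise exactly two do.
So at least three letters are defined at every vertex,
and consequently at least $2^{k}$ elements of $\mathbb{F}$ of length exactly $k$ are defined there.
Whether an element of length $l$ is defined at $v$ is determined by the $2l$-view of $v$, and it acts there as a word in $\Phi$ of length at most $2l$.

{\em Step 2: pointers.}
Free groups are orderable \cite{Neumann}, so we may fix a total order on $\mathbb{F}$ invariant under right multiplication.
Let $g_{v}$ be the greatest element of length at most $2k$ that is defined at $v$.
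It is determined by the $4k$-view of $v$.
Put
$$H = \{v \in A \colon g_{v} = 1\} \quad \mbox{and} \quad D = A \setminus H.$$
For $v \in D$, the {\em pointer} of $v$ is the port by which the rightmost letter of $g_{v}$ leaves.
Let $p(v)$ be the edge to which the pointer is attached.

We claim that $p \colon D \rightarrow B$ is injective, and hence a move.
Suppose that $p(v) = p(v')$ where $v \neq v'$.
The two pointers occupy the two ends of this edge.
So there is a letter $\ell$ with $\ell v = v'$ such that $g_{v} = x\ell$ and $g_{v'} = x'\ell^{-1}$, both products being reduced.
Now $x$ is defined at $v'$ and $x'$ is defined at $v$, and both have length less than $2k$.
Therefore
$$g_{v} = x\ell \leq g_{v'}\ell = x' \leq g_{v}.$$
Thus $x' = g_{v}$ has rightmost letter $\ell$, which is impossible because $x'\ell^{-1}$ is reduced.

{\em Step 3: vertices without pointers are far apart.}
Let $v,v' \in H$ and suppose that $gv = g'v'$, where $g$ and $g'$ have length at most $k$.
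Then $h = g'^{-1}g$ has length at most $2k$ and is defined at $v$, while $h^{-1}$ is defined at $v'$.
By the definition of $H$, both $h \leq 1$ and $h^{-1} \leq 1$.
Hence $h = 1$, so that $g = g'$ and $v = v'$.
Taking $g' = 1$ shows also that $gv \in D$ whenever $g$ has length exactly $k$.
For $m \in [M]$, put $\alpha(v,m) = gv$, where $g$ is the $m$th smallest element of length $k$ defined at $v$.
We have shown that
$$\alpha \colon H \times [M] \rightarrow D$$
is an injection.

{\em Step 4: deep vertices.}
Put $B' = B \setminus p(D)$.
Let $v \in D$, and number the two ports of $v$ other than its pointer by $\epsilon = 0,1$ in increasing order.
Let the port numbered $\epsilon$ be attached to the end $(\beta,j)$.
If $\beta \in B'$, put $\psi_{\epsilon}(v) = (\beta,j)$.
Otherwise the other end of $\beta$ holds the pointer of a vertex $u \in D$, and we put $\psi_{\epsilon}(v) = u$.
In both cases $\psi_{\epsilon}(v)$ determines the end $(\beta,j)$, and so determines $v$ and $\epsilon$.
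Thus
$$\psi \colon D \times \{0,1\} \rightarrow D \sqcup (B' \times [2])$$
is an injection.
It follows that a value $\psi_{\epsilon_{l}} \cdots \psi_{\epsilon_{1}}(v)$, together with the number $l$, determines $v$ and the string $\epsilon_{1} \ldots \epsilon_{l}$.

Call $v \in D$ {\em deep} if, for every string of length $k$, the value $\psi_{\epsilon_{k}} \cdots \psi_{\epsilon_{1}}(v)$ is defined and lies in $D$.
Let $E$ be the set of deep vertices.
For $v \in E$, let $\alpha(v,m)$ be the value given by the $m$th string of length $k$.
This is a second injection
$$\alpha \colon E \times [M] \rightarrow D.$$

Put $Y = p(E) \cup B'$, a disjoint union.
Define $\kappa \colon D \rightarrow Y \times [2k]$ as follows.
If $u \in E$, put $\kappa(u) = (p(u),1)$.
If $u \in D \setminus E$, then some string of length $l \leq k$ leads from $u$ to an end $(\beta,j)$ with $\beta \in B'$.
Take the lexicographically first among the shortest such strings, and put $\kappa(u) = (\beta, 2l-2+j)$.
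By the previous observation about $\psi$, the map $\kappa$ is injective.

{\em Step 5: selection.}
Put $N = H \cup E$ and define
$$\Theta \colon N \times [M] \rightarrow Y \times [4k]$$
to be $\kappa\alpha$ on $H \times [M]$, and $\kappa\alpha$ with its second coordinate increased by $2k$ on $E \times [M]$.
This is an injection.
The vertex $\alpha(v,m)$ is reached from $v$ by a word in $\Phi$ of length at most $2k$,
and the edge in $\kappa(\alpha(v,m))$ is reached by a further word of length at most $2k$.
These words, and all the case distinctions made in choosing them, depend only on the $4k$-views of the vertices reached from $v$ by words of length at most $4k$.
The same is true of membership of $H$ and of $E$.
By Lemma~\ref{lem:views}, the sets $H$, $E$ and $Y$ are therefore figures, and $\Theta$ is $8k$-local.

Inequality \eqref{eq:count} is now the hypothesis of Lemma~\ref{lem:selection} with $r = 8k$ and $C = 4k$.
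So there is a move from $N$ into $Y$.
On the remaining vertices, which form $D \setminus E$, we use $p$, and the image $p(D \setminus E)$ is disjoint from $Y$.
Together these give a move from $A$ into $B$.
\end{proof}

\begin{center}
{\bf Proof of Theorem~\ref{thm:main}}
\end{center}

Suppose that $3a \leq 2b$, and let $\Phi$ be given by Proposition~\ref{prop:three-two}.
By Lemma~\ref{lem:views}, there are $F$ and $m$ such that $t_{\Phi}(r) \leq m\,c_{F}(r) + 1$ for all $r$.
Since $S$ has moderate complexity, there are arbitrarily large $r$ with $c_{F}(r) \leq 2^{2^{r/48}}$.
For such an $r$, put $k = \lfloor r/24 \rfloor$.
Then
$$t_{\Phi}(24k) \leq m\,2^{2^{(k+1)/2}} + 1,$$
and this implies \eqref{eq:count} once $k$ is large.
Hence $a \leq b$.
Proposition~\ref{prop:reduction} now shows that $\mathsf{T}(S)$ is almost unperforated, and the theorem is proved.\\

We can now pass from the type monoid back to invariant means.

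\begin{theorem}[The Tarski alternative]\label{thm:TA} Let $S$ be a Boolean monoid of moderate complexity.
\begin{enumerate}

\item For each non-zero idempotent $e$, the local monoid $eSe$ either has an invariant mean or is weakly paradoxical, and not both.

\item If $f$ is large and $\mu(e) < \mu(f)$ for every invariant mean $\mu$ on $S$, then $e \leq_{J} f$.

\end{enumerate}
\end{theorem}
\begin{proof} (1) Local monoids inherit moderate complexity, so we may take $e = 1$.
If there is no invariant mean, Lemma~\ref{lem:means} applies with $a = 2\mathbf{u}$ and $b = \mathbf{u}$.
Theorem~\ref{thm:main} then gives $2\mathbf{u} \leq \mathbf{u}$.
Conversely, this inequality is incompatible with the existence of an invariant mean.

(2) Apply Lemma~\ref{lem:means} and Theorem~\ref{thm:main} to $\delta(e)$ and $\delta(f)$.
\end{proof}

\begin{remark}{\em The paradox in part (1) cannot in general be made strong, in the sense that $2\mathbf{u} = \mathbf{u}$.
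Consider the Cuntz inverse monoid of finite prefix replacements on $\{0,1,2\}^{\mathbb{N}}$.
It is weakly paradoxical, and each $c_{F}$ grows at most exponentially.
But the parity of the number of cylinders that make up a figure is preserved by moves, so $2\mathbf{u} \neq \mathbf{u}$.}
\end{remark}

We finish with three applications, beginning with group actions.
A minimal action on a Boolean space has {\em dynamical comparison} if, for non-empty clopen sets $U$ and $V$,
the inequalities $\mu(U) < \mu(V)$ for all invariant Radon probability measures imply that $U \leq_{J} V$ in $S(G,X)$.

\begin{corollary}\label{cor:actions} Let an arbitrary group $G$ act on a Boolean space $X$.
\begin{enumerate}

\item In each of the cases of Proposition~\ref{prop:examples}, the clopen type semigroup is almost unperforated,
and $X$ either carries an invariant Radon probability measure or is paradoxical with clopen pieces.
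If the action is minimal, then it has dynamical comparison.

\item If the clopen type semigroup is not almost unperforated, then there are a finite set $K \subseteq G$, a finite clopen partition $\mathcal{P}$ and $\varepsilon > 0$ such that,
for all large $r$, some part $U$ of $\mathcal{P}$ has an independent family of at least $2^{\varepsilon r}$ translates $g^{-1}U$ with $g \in K^{r}$.

\end{enumerate}
\end{corollary}
\begin{proof} (1) Use Theorems~\ref{thm:main} and~\ref{thm:TA}, noting that every non-empty clopen set is large when the action is minimal.

(2) By Theorem~\ref{thm:main} and Lemma~\ref{lem:patterns}, there are $K$, $\mathcal{P}$ and $\varepsilon > 0$
with $P(K^{r},\mathcal{P}) > 2^{2^{2\varepsilon r}}$ for all large $r$.
Now compare with \eqref{eq:sauer}.
\end{proof}

A group definable in a first-order structure is {\em definably amenable} if its definable subsets carry a left-invariant finitely additive probability measure.
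The failure of this property is characterized in \cite{HPP} by a paradox in which definable sets are counted with multiplicities.
For structures without the independence property, or NIP structures, the multiplicities can be removed.
These include all o-minimal structures and the $p$-adic fields.

\begin{corollary}\label{cor:nip} Let $G$ be a group definable in an NIP structure.
Either $G$ is definably amenable, or there are pairwise disjoint definable sets $A_{1}, \ldots, A_{m}, B_{1}, \ldots, B_{n} \subseteq G$ and elements $g_{i},h_{j} \in G$ such that
$$G = \bigsqcup_{i=1}^{m} g_{i}A_{i} = \bigsqcup_{j=1}^{n} h_{j}B_{j}.$$
\end{corollary}
\begin{proof} Let $G$ act on the Stone space of its Boolean algebra of definable subsets.
The translates of a definable set are instances of a single formula, so by the NIP hypothesis their independent families have bounded size.
The action is therefore null, and part (1) of Corollary~\ref{cor:actions} applies.
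\end{proof}

Finally, let $\mathcal{G}$ be a second-countable, Hausdorff, minimal, topologically principal ample groupoid with compact unit space.
Its type semigroup is the type monoid of its Boolean monoid of compact open bisections.
Rainone and Sims \cite{RS} proved that, when this monoid is almost unperforated, the reduced $C^{\ast}$-algebra of $\mathcal{G}$ is stably finite or purely infinite.
Theorem~\ref{thm:main} therefore has the following consequence, in which $\mathcal{G}$ need not be amenable.

\begin{corollary} Let $\mathcal{G}$ be as above, and suppose that its monoid of compact open bisections has moderate complexity.
Then $C^{\ast}_{r}(\mathcal{G})$ is either stably finite or purely infinite.
\end{corollary}

\end{document}
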